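\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\PGL{\operatorname{PGL}}
\def\SL{\operatorname{SL}}
\def\Pic{\operatorname{Pic}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cN{\mathcal{N}}
\def\cX{\mathcal{X}}
\def\cD{\mathcal{D}}
\def\cZ{\mathcal{Z}}
\def\cO{\mathcal{O}}

\title{Horocycle sums and the cubic moment over varying quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate the cubic moment of $L(\pi\times\theta_\chi,1/2)$, where $\pi$ is a fixed cusp form and $\chi$ runs over the anticyclotomic characters of weight $k$ and level at most $X$ of all imaginary quadratic fields. For $X\le k^{4/3}$, the entire sum satisfies the bound that the Weyl exponent predicts for a single term. We prove the same for the sixth moment of the Hecke $L$-functions $L(\chi,1/2)$, and for the sixth moment of all Dirichlet twists of $\pi$ of conductor at most $t^{3/4}$ at one height $t$. The proofs combine decoupling along horocycles with a count of close pairs of CM points of different discriminants.
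\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview and motivation}
Nelson \cite{N}, extending work of Conrey--Iwaniec \cite{CI} and Petrow--Young \cite{PY}, proved Weyl-type bounds over number fields by estimating a cubic moment. In that approach the field is fixed, and each conductor requires a family of its own. It is natural to ask what happens when the field varies, and how often the Weyl bound can be nearly attained among all fields and conductors together. We answer these questions for anticyclotomic characters of imaginary quadratic fields whose infinity type is large.

Let $\Delta<0$ be a discriminant. Write $\Delta=c^2D_K$ with $K=\Q(\sqrt\Delta)$, and let $\cO=\Z+c\cO_K$. For $k\ge1$, let $\cX(\Delta,k)$ be the set of characters $\chi$ of $\mathbb{A}_K^\times/K^\times\mathbb{A}_\Q^\times$ such that $\chi_\infty(z)=(z/\bar z)^k$ and $\cO$ is the largest order for which $\chi$ is trivial on $\widehat{\cO}^\times$. The theta series $\theta_\chi$ is then a newform of weight $2k+1$ and level $|\Delta|$.

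Fix a cuspidal automorphic representation $\pi$ of $\PGL_2$ over $\Q$, unramified at every prime. If $\pi$ is holomorphic of weight $2\kappa$, then in statements involving $\pi$ and $k$ we assume $k\ge\kappa$. The values $L(\pi\times\theta_\chi,1/2)$ are nonnegative, and their analytic conductor is $\asymp(|\Delta|k^2)^2$.

\begin{theorem}\label{thm:cubic}
For all $X\ge1$,
\begin{equation}\label{eq:cubic}
\sum_{|\Delta|\le X}\ \sum_{\chi\in\cX(\Delta,k)}L(\pi\times\theta_\chi,1/2)^3\ll (Xk)^\eps\,(Xk^2+X^{5/2}).
\end{equation}
The inner sum for a single $\Delta$ is $\ll(|\Delta|k)^\eps(|\Delta|k^2+|\Delta|^{3/2})$.
\end{theorem}

\begin{theorem}\label{thm:hecke}
Both estimates of Theorem \ref{thm:cubic} hold with $|L(\chi,1/2)|^6$ in place of $L(\pi\times\theta_\chi,1/2)^3$.
\end{theorem}

Throughout, $\eps>0$ is arbitrarily small and may change from one occurrence to the next. Implied constants depend at most on $\eps$ and $\pi$. In particular, they do not depend on $K$.

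The sum \eqref{eq:cubic} has about $X^{3/2}$ terms. Inserting the Weyl bound termwise would give $X^{5/2}k^2$, and summing the estimate for a single $\Delta$ gives at best $X^2k^2$. An optimal large sieve inequality would give the bound $Xk^2$ only for the second moment. The point of the theorems is that for $X\le k^{4/3}$ the sum over discriminants costs nothing.

\begin{corollary}
If $|\Delta|\le k^4$ and $\chi\in\cX(\Delta,k)$, then
\[
L(\pi\times\theta_\chi,1/2)\ll(|\Delta|k^2)^{1/3+\eps},\qquad L(\chi,1/2)\ll(|\Delta|k^2)^{1/6+\eps}.
\]
If $X\le k^{4/3}$ and $\delta>0$, then all but $O((Xk^2)^{6\delta+\eps})$ of the characters in $\bigcup_{|\Delta|\le X}\cX(\Delta,k)$ satisfy
\[
L(\pi\times\theta_\chi,1/2)\le(Xk^2)^{1/3-2\delta},\qquad |L(\chi,1/2)|\le(Xk^2)^{1/6-\delta}.
\]
\end{corollary}
\begin{proof}
Both assertions follow from the theorems by positivity.
\end{proof}

\subsection{The strategy}
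By Waldspurger's formula, the values in \eqref{eq:cubic} are essentially the squared Fourier coefficients, on class groups, of the values of one function $\varphi_k\in\pi$ at CM points. This function does not depend on $\Delta$. Its modulus varies at scale $1/k$, and we show that its $L^6$-norm is $O(k^\eps)$. Hence the sum of $|\varphi_k|^6$ over any $1/k$-separated set is $O(k^{2+\eps})$.

There are about $X^{3/2}$ CM points of discriminant at most $X$, so they can be $1/k$-separated only if $X\ll k^{4/3}$. They do form clusters in this range. We show, however, that on average over \emph{each} discriminant a point has only $O(X^\eps)$ neighbors of all discriminants. A weighted Hausdorff--Young inequality then finishes the proof.

\subsection{The basic inequality}
The $L^6$ bounds that we need come from the cone decoupling theorem of Bourgain--Demeter \cite{BD}, transported to the horocycle flow. The notation is explained in \S\ref{sec:notation}.

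\begin{theorem}\label{thm:dec}
Let $L\le T$ be powers of two, and let $\varphi_0,\dots,\varphi_{T-1}$ be banded functions on $[G]$. For a set $J$ of indices, put $\Phi_J:=\sum_{j\in J}n(j)\varphi_j$. Then
\[
\Big\|\sum_{0\le j<T}n(j)\varphi_j\Big\|_6\ll T^\eps\Big(\sum_B\|\Phi_B\|_6^2+L^{-2/3}\sum_j\cN_1(\varphi_j)^2\Big)^{1/2},
\]
where $B$ runs over the $T/L$ consecutive blocks of length $L$.
\end{theorem}

We take $L=1$ for cusp forms. Larger $L$ is needed for the lattice sums that replace Eisenstein series in the proof of Theorem \ref{thm:hecke}.

\subsection{Application to Dirichlet twists}
The same method applies to the split torus.

\begin{theorem}\label{thm:twist}
For $t\ge2$ and $1\le Q\le t^{3/4}$,
\[
\sum_{q\le Q}\ \sum_{\substack{\chi \bmod q\\ \mathrm{primitive}}}|L(\pi\otimes\chi,1/2+it)|^6\ll(Qt)^{2+\eps}.
\]
\end{theorem}

There is no average over $t$ here. Once more, the right side is the sixth power of the Weyl bound for one term.

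\subsection{Further remarks}
The prototypes of these estimates are Heath-Brown's twelfth moment of $\zeta$ \cite{HB} and Jutila's sixth moment of modular $L$-functions \cite{J}, recently extended to all levels by Pearce-Crump \cite{PC}. Versions with characters are due to Jutila--Motohashi \cite{JM}, Nunes \cite{Nu} and Mili\'cevi\'c--White \cite{MW}. All of these concern one modulus at a time. Yang \cite{Y} obtains a non-split Motohashi formula and a twisted second moment for a given quadratic extension. We know of no earlier published moment bound of Weyl strength that includes a full sum over fields or moduli.

Bounding a period by spreading it over a neighborhood is a technique of Bernstein--Reznikov \cite{BR} and Reznikov \cite{R}. The $L^4$-norms of weight vectors are bounded in \cite[Thm 2.6]{BR}, and Blomer--Jana--Nelson \cite{BJN} reached the Weyl exponent for triple products by developing that work. Twisted horocycle sums were studied by Venkatesh \cite{V} and Flaminio--Forni--Tanis \cite{FFT}. Bourgain \cite{B} applied decoupling to $\zeta$. The passage from a flat decoupling inequality to a curved one by repeated linearization appears in Beltran--Hickman--Sogge \cite{BHS}. For a single discriminant, Lemma \ref{lem:linnik} below is Linnik's basic lemma (see \cite{ELMV}).

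Our results fall short of the two main open problems in this direction. They give no Weyl bound in the discriminant alone: for bounded $k$, they recover only convexity for an individual value. Nor do they go below the Weyl exponent for any prescribed character.

\subsection{Organization of this paper}
Part \ref{part:one} is analytic. We prove Theorem \ref{thm:dec} in \S\ref{sec:dec} and apply it to cusp forms and lattice sums in \S\ref{sec:test}. Part \ref{part:two} is arithmetic. We treat CM periods in \S\ref{sec:cm}, deduce Theorems \ref{thm:cubic} and \ref{thm:hecke} in \S\ref{sec:main}, and prove Theorem \ref{thm:twist} in \S\ref{sec:twist}.

\subsection{General notation and conventions}\label{sec:notation}
We write $e(x):=e^{2\pi ix}$. All $L$-functions are taken without archimedean factors. Let $G:=\PGL_2(\R)$ and $[G]:=\PGL_2(\Z)\backslash G$, with its invariant probability measure. The map $g\mapsto|\det g|^{-1/2}\Z^2g$ identifies $[G]$ with the space of lattices of covolume one in $\R^2=\mathbb{C}$. The group $G$ acts on functions by $g\varphi(x):=\varphi(xg)$, preserving every $L^p$-norm. Put
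\[
n(x):=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(y):=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad n'(z):=\begin{pmatrix}1&0\\z&1\end{pmatrix},
\]
and let $\mathbf e,\mathbf h,\mathbf f$ be the generators of $n(s),a(e^s),n'(s)$. For $k\ge1$, set
\[
\cN_k(\varphi):=\|\varphi\|_6+k^{-1}\big(\|\mathbf e\varphi\|_6+\|\mathbf h\varphi\|_6+\|\mathbf f\varphi\|_6\big).
\]
We say that $\varphi$ has \emph{weight} $2k$ if $\varphi(u\Lambda)=u^{2k}\varphi(\Lambda)$ for all lattices $\Lambda$ and all $|u|=1$.

Let $\Sigma:=\{\xi\in\R:1/32\le|\xi|\le1/2\}$. We call a $C^1$ function $\varphi$ on $[G]$ \emph{banded} if it is bounded together with its first derivatives and, for each $x\in[G]$, the Fourier transform of $s\mapsto\varphi(xn(s))$ is supported in $\Sigma$.

\part{Sixth moments on the space of lattices}\label{part:one}

\section{Decoupling along horocycles}\label{sec:dec}

\subsection{The cone}
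We use \cite[Thm 1.2]{BD} in the following standard form. Suppose that for each integer $0\le r<R$, the function $U_r\in L^6(\R^3)$ has Fourier transform supported within distance $R^{-2}$ of
\[
\{\xi(1,\tau,\tau^2):\xi\in\Sigma,\ r/R\le\tau\le(r+1)/R\}.
\]
Then
\begin{equation}\label{eq:BD}
\Big\|\sum_rU_r\Big\|_6\ll R^\eps\Big(\sum_r\|U_r\|_6^2\Big)^{1/2}.
\end{equation}
The surface here is a linear image of a compact part of the light cone that avoids the vertex.

\subsection{Linearization}
Retain the notation of Theorem \ref{thm:dec}. Put $\tau_j:=j/T$. For $x\in[G]$ and $p=(p_0,p_1,p_2)\in\R^3$, define
\[
U_J(x,p):=\sum_{j\in J}\varphi_j\big(x\,n(j+p_0+p_1\tau_j+p_2\tau_j^2)\big).
\]

\begin{lemma}\label{lem:lin}
For every $p$ and $J$,
\[
\|U_J(\cdot,p)\|_6=\|\Phi_J\|_6+O\Big(\frac{(1+|p|)^2}{T}\sum_{j\in J}\cN_1(\varphi_j)\Big).
\]
\end{lemma}
\begin{proof}
For $|p|>T/2$ the error term exceeds both norms, so suppose $|p|\le T/2$. Put $y:=1+p_1/T$, $z:=-p_2/T^2$ and $g:=n(p_0)a(y)n'(z)$. With $d_j:=1+zj\in[1/2,3/2]$, matrix multiplication gives
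\[
g\,n(j)=n(p_0+yj/d_j)\,a(y/d_j^2)\,n'(z/d_j).
\]
Let $\eta:=(1+|p|)^2/T$. Then
\[
yj/d_j=j+p_1\tau_j+p_2\tau_j^2+O(\eta),\qquad \log(y/d_j^2)\ll\eta,\qquad z/d_j\ll\eta.
\]
Thus $g\,n(j)=n(j+p_0+p_1\tau_j+p_2\tau_j^2)\,b_j$, where $b_j$ is a product of three exponentials of Lie algebra elements of size $O(\eta)$. Consequently $\|b_j\varphi_j-\varphi_j\|_6\ll\eta\,\cN_1(\varphi_j)$. Summing over $j$, we obtain
\[
\|g\Phi_J-U_J(\cdot,p)\|_6\ll\eta\sum_{j\in J}\cN_1(\varphi_j).
\]
Since $\|g\Phi_J\|_6=\|\Phi_J\|_6$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:step}
Let $R$ divide $T$, and split $J:=\{0,\dots,T-1\}$ into consecutive intervals $J_0,\dots,J_{R-1}$ of equal length. Then
\[
\|\Phi_J\|_6\ll R^\eps\Big(\sum_r\|\Phi_{J_r}\|_6^2\Big)^{1/2}+R^5T^{-1/2}\Big(\sum_j\cN_1(\varphi_j)^2\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Fix a Schwartz function $\omega$ on $\R^3$ with $\int|\omega|^6=1$ and Fourier support in the unit ball. Put $\omega_R(p):=R^{-1}\omega(p/R^2)$, so that $\int|\omega_R|^6=1$. As a function of $p$, the $j$th term of $U_J(x,p)$ has Fourier support in $\Sigma\cdot(1,\tau_j,\tau_j^2)$. Hence, for each $x$, the inequality \eqref{eq:BD} applies to the functions $\omega_RU_{J_r}(x,\cdot)$.

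Taking $L^6$-norms in $x$ and applying Minkowski's inequality, we get
\[
\|\omega_RU_J\|\ll R^\eps\Big(\sum_r\|\omega_RU_{J_r}\|^2\Big)^{1/2},
\]
with norms in $L^6([G]\times\R^3)$. By Lemma \ref{lem:lin}, each $I\subseteq J$ satisfies
\[
\|\omega_RU_I\|=\|\Phi_I\|_6+O\Big(R^4T^{-1}\sum_{j\in I}\cN_1(\varphi_j)\Big).
\]
The total error is $\ll R^5T^{-1}\sum_j\cN_1(\varphi_j)$, and Cauchy--Schwarz completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dec}}
Fix $L$. Let $D(T)$ be the least constant that can replace $O(T^\eps)$ in the theorem. The triangle inequality and Cauchy--Schwarz give $D(T)\le(T/L)^{1/2}$. For $T=2^m$, take $R:=\min(2^{\lfloor m/30\rfloor},T/L)$. Then $R^5T^{-1/2}\le T^{-1/3}\le L^{-1/3}$. Each $\Phi_{J_r}$ is a translate of a sum of the same kind of length $T/R$. Lemma \ref{lem:step} therefore gives
\[
D(T)\le CR^\eps D(T/R)+C,
\]
where $C$ depends only on $\eps$.

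We show by induction on $T$ that $D(T)\le AT^{2\eps}$, for some $A\ge2C$ depending only on $\eps$. If $R=T/L$, then $D(T)\le2CT^\eps$. If $R<T/L$ and $R^\eps\ge2C$, then the inductive hypothesis gives $D(T)\le\frac12AT^{2\eps}+C$. In the remaining case, $T$ is bounded in terms of $\eps$, and the bound $D(T)\le T^{1/2}$ suffices. \qed

\section{Estimates for test functions}\label{sec:test}

\subsection{Cusp forms}\label{sec:cusp}
We identify $\pi$ with the space of its smooth vectors that are spherical at every prime. These are functions on $[G]$, bounded together with all their derivatives. Each $\varphi\in\pi$ has an expansion
\begin{equation}\label{eq:fourier}
\varphi(n(x)a(y))=\sum_{m\ne0}\frac{\lambda(|m|)}{|m|^{1/2}}W(my)e(mx),
\end{equation}
and is determined by its Kirillov function $W$. We need the following facts about this model (see \cite{JL} and \cite[\S3.2]{MV}).
\begin{itemize}
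\item Every $W\in C_c^\infty(\R^\times)$ occurs, and $\|\varphi\|_2^2$ is a fixed multiple of $\|W\|^2:=\int|W(y)|^2\,dy/|y|$.
\item The element $n(x)$ multiplies $W(y)$ by $e(xy)$, and $a(r)$ sends $W(y)$ to $W(ry)$. Thus $\mathbf e=2\pi iy$ and $\mathbf h=y\partial_y$. Since the Casimir operator acts by a scalar, $\mathbf f$ acts by $y^{-1}$ times a fixed quadratic polynomial in $\mathbf h$.
\item There are fixed $\delta,d>0$ such that $W(y)\ll\min(|y|,1/|y|)^\delta\mathcal S_d(\varphi)$, where $\mathcal S_d$ is the $L^2$-Sobolev norm of order $d$.
\end{itemize}

\begin{lemma}\label{lem:dyadic}
If $W$ is supported in $r/2\le|y|\le2r$ for some $r>0$, then
\[
\|\varphi\|_6\ll\|W\|^{1-\eps}\big(\|W\|+\|\mathbf hW\|\big)^\eps.
\]
\end{lemma}
\begin{proof}
After translating by $a(8r)$, we may assume that $r=1/8$. Fix a smooth function $W_0$, supported in $1/32\le|y|\le1/3$ and equal to $1$ for $1/16\le|y|\le1/4$. The corresponding $\varphi_0\in\pi$ is banded. Expanding $W$ in a Fourier series on $[-1/2,1/2]$ gives
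\[
W(y)=W_0(y)\sum_jc_je(jy),\qquad \varphi=\sum_jc_j\,n(j)\varphi_0.
\]
Apply Theorem \ref{thm:dec}, with $L=1$ and exponent $\eps/2$, to each dyadic range of $j$. Summing over these ranges gives
\[
\|\varphi\|_6^2\ll\sum_j(1+|j|)^{2\eps}|c_j|^2.
\]
The lemma follows from H\"older's inequality and Parseval's identity.
\end{proof}

\begin{lemma}\label{lem:weight}
A unit vector $\varphi_k\in\pi$ of weight $2k$ satisfies $\cN_k(\varphi_k)\ll k^\eps$.
\end{lemma}
\begin{proof}
Let $\varphi$ be $\varphi_k$, or $k^{-1}$ times one of its first derivatives. Then $\mathcal S_j(\varphi)\ll_jk^j$ for each integer $j\ge0$. Use a smooth dyadic partition of unity to write the Kirillov function of $\varphi$ as $\sum_{r\in2^\Z}W_r$, with $W_r$ supported in $r/2\le|y|\le2r$. Then
\[
\|W_r\|\ll\min\big(1,k^d\min(r,1/r)^\delta\big),\qquad \|\mathbf hW_r\|\ll k.
\]
Applying Lemma \ref{lem:dyadic} and summing over $r$ gives $\|\varphi\|_6\ll k^\eps\log(2k)$.
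\end{proof}

\subsection{Lattice sums}
For an even function $f$ on $\mathbb{C}$, let $E_f(\Lambda)$ be the sum of $f$ over the primitive vectors of $\Lambda$. The map $f\mapsto E_f$ is $G$-equivariant. Siegel's mean value theorem \cite{S} states that $\int_{[G]}E_f=\zeta(2)^{-1}\int_{\mathbb{C}}f$.

\begin{lemma}\label{lem:lattice}
Let $A$ be smooth, even and supported in $1/2\le|v|\le2$. For $M\ge1$, put $f(v):=A(v/\sqrt M)(v/\bar v)^k$. Then
\[
\cN_k(E_f)\ll k^\eps M^{1/2}(1+M/k)\,\|A\|_{C^{d_0}},
\]
where $d_0$ is an absolute constant.
\end{lemma}
\begin{proof}
We normalize $\|A\|_{C^{d_0}}=1$. The Lie algebra acts by linear vector fields, so each first derivative of $f$ is $k$ times a function of the same form. It thus suffices to bound $\|E_f\|_6$.

Write $v=y(1+i\sigma)$. By a partition of unity and a rotation, we may assume that $f$ is supported in $|\sigma|\le1$. We then replace $f$ by its translate under $a(k)$. With $Y:=k/M$, it takes the form
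\[
f(y,\sigma)=A_1(y\sqrt Y,\sigma/k)\,e^{2ik\arctan(\sigma/k)}.
\]
Here $A_1$ has bounded derivatives up to order $d_0-1$, and $f$ is supported in $y^2\asymp1/Y$, $|\sigma|\le k$. In these coordinates, $n(s)$ translates $\sigma$ by $s$, and
\[
\mathbf e=\partial_\sigma,\qquad \mathbf h=\tfrac12y\partial_y-\sigma\partial_\sigma,\qquad \mathbf f=\sigma y\partial_y-\sigma^2\partial_\sigma.
\]

Two non-proportional lattice vectors satisfy $|yy'(\sigma-\sigma')|\ge1$. Hence, up to sign, the primitive vectors with $y^2\asymp1/Y$ have slopes spaced $\gg Y$ apart. So if $f^*$ is supported in $y^2\asymp1/Y$ and $I$ is an interval of length $\ell\ge1$, then
\begin{equation}\label{eq:spacing}
f^*(y,\sigma)\ll(1+\operatorname{dist}(\sigma,I))^{-2}\quad\Longrightarrow\quad\|E_{|f^*|}\|_\infty\ll1+\ell/Y.
\end{equation}

On the support of $f$, the derivative of $(k/\pi)\arctan(\sigma/k)$ lies in $[1/(2\pi),1/\pi]$. Integration by parts shows that the Fourier transform of $f$ in $\sigma$, together with its first two derivatives, is $O(k^{-1}(1+|\xi|)^{-2})$ for $\xi\notin[1/8,3/8]$. Fix a Schwartz function $\rho$ whose Fourier transform equals $1$ on $[1/8,3/8]$ and is supported in $[1/16,7/16]$. Poisson summation gives
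\[
f(y,\sigma)=\sum_{|j|\le k}f(y,j)\rho(\sigma-j)+O\big(k^{-1}(1+|\sigma|)^{-2}\big).
\]
The error term is supported in $y^2\asymp1/Y$, and its contribution is acceptable by \eqref{eq:spacing}. The main term contributes $\sum_jn(-j)E_{f_j}$, where $f_j(y,\sigma):=f(y,j)\rho(\sigma)$.

By \eqref{eq:spacing}, the function $E_{f_j}$ and its first derivatives are $O(1+1/Y)$, so $E_{f_j}$ is banded. By Siegel's theorem, their $L^1$-norms are $O(1/Y)$. Hence
\[
\cN_1(E_{f_j})\ll(1+1/Y)^{5/6}Y^{-1/6}.
\]
If $Y<1$, Theorem \ref{thm:dec} with $L=1$ gives $\|E_f\|_6\ll k^{1/2+\eps}/Y$, which suffices. If $Y\ge1$, we take for $L$ the largest power of two not exceeding $Y$. By \eqref{eq:spacing}, each block sum $\Phi_B$ is then $O(1)$. Theorem \ref{thm:dec} gives
\[
\|E_f\|_6^2\ll k^\eps\big(k/Y+Y^{-2/3}\cdot k\cdot Y^{-1/3}\big)\ll k^\eps M.\qedhere
\]
\end{proof}

\part{Moments of $L$-functions}\label{part:two}

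\section{Periods over CM points}\label{sec:cm}

In this section and the next, $\cD$ denotes either the set of all discriminants $\Delta<0$ with $X/2<|\Delta|\le X$, or a set consisting of one such discriminant. We assume that $\cD$ is nonempty.

\subsection{A weighted Hausdorff--Young inequality}
Let $H$ be an abelian group of order $h$. For functions $b:H\to\mathbb{C}$ and $m:H\to\R_{>0}$,
\begin{equation}\label{eq:HY}
\sum_{\chi\in\widehat H}\Big|\sum_{z\in H}\chi(z)b(z)\Big|^6\le h^4\Big(\sum_zm(z)\Big)\sum_z\frac{|b(z)|^6}{m(z)}.
\end{equation}
Indeed, the Hausdorff--Young inequality bounds the left side by $h(\sum|b|^{6/5})^5$. H\"older's inequality gives $(\sum|b|^{6/5})^5\le(\sum|b|^6/m)(\sum m^{1/4})^4$ and $(\sum m^{1/4})^4\le h^3\sum m$.

\subsection{Close pairs}
Let $\cZ_\Delta$ be the set of roots, in the upper half-plane, of the primitive positive definite binary forms of discriminant $\Delta$. It consists of $h(\Delta)\ll|\Delta|^{1/2+\eps}$ orbits under $\Gamma:=\SL_2(\Z)$. Put $\cZ:=\bigcup_{\Delta\in\cD}\cZ_\Delta$. For $z\in\cZ$, set
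\[
m(z):=\#\{z'\in\cZ:\operatorname{dist}(z,z')\le2/k\},
\]
where the distance is hyperbolic.

\begin{lemma}\label{lem:linnik}
For each $\Delta\in\cD$,
\[
\sum_{z\in\Gamma\backslash\cZ_\Delta}m(z)\ll X^\eps\big(X^{1/2}+|\cD|X/k^2\big).
\]
\end{lemma}
\begin{proof}
The terms $z'=z$ contribute $h(\Delta)$. Stabilizers in $\Gamma$ have bounded order, so it remains to count the $\Gamma$-orbits of pairs $(z,z')$ with $z\in\cZ_\Delta$, $z'\in\cZ$ and $0<\operatorname{dist}(z,z')\le2/k$.

Let $Q,Q'$ be the forms attached to such a pair. Write
\[
\operatorname{disc}(xQ+yQ')=\Delta x^2+bxy+\Delta'y^2.
\]
Then $|b|=2(\Delta\Delta')^{1/2}\cosh\operatorname{dist}(z,z')$, and so
\begin{equation}\label{eq:close}
0<b^2-4\Delta\Delta'\ll X^2/k^2.
\end{equation}
The pair $(Q,Q')$ is an integral representation of the nondegenerate binary form $(\Delta,b,\Delta')$ by the ternary form $\operatorname{disc}$. By a theorem of Venkov and Pall \cite[Prop 3.4]{ELMV}, the number of such representations modulo $\mathrm{SO}_{\operatorname{disc}}(\Z)$ is $O(\ell X^\eps)$, where $\ell^2$ is the largest square dividing $\gcd(\Delta,b,\Delta')$. The image of $\Gamma$ has finite index in $\mathrm{SO}_{\operatorname{disc}}(\Z)$. It therefore suffices to show, for each $\ell$ with $\ell^2\mid\Delta$, that there are $O(X^{1+\eps}|\cD|/(k\ell)^2)$ possibilities for $(b,\Delta')$.

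Suppose first that $\cD=\{\Delta\}$. Then $|b|-2|\Delta|$ is a positive multiple of $\ell^2$, and it is $O(X/k^2)$ by \eqref{eq:close}. This gives the required count.

In the other case, $|\cD|\asymp X$. Write $(\Delta,b,\Delta')=\ell^2(a_1,b_1,c_1)$ and $\nu:=b_1^2-4a_1c_1$. Then
\[
0<\nu\le Z,\qquad Z\ll X^2/(k^2\ell^4),\qquad b_1\ll|a_1|.
\]
For given $\nu$, the congruence $b_1^2\equiv\nu\pmod{a_1}$ leaves $O(X^\eps\gcd(\nu,a_1))$ choices of $b_1$, and these determine $c_1$. Since $\sum_{1\le\nu\le Z}\gcd(\nu,a_1)\ll X^\eps Z$ for every $Z>0$, we are done.
\end{proof}

\subsection{The sixth moment of periods}
For a finite idele $s$ of $K$, let $\Lambda_s$ be the lattice $K\cap s\widehat\cO\subset\mathbb{C}$, rescaled by a positive real number to have covolume one. Let $\psi$ be a smooth function on $[G]$ of weight $2k$, and let $\chi\in\cX(\Delta,k)$. The product $\chi(s)\psi(\Lambda_s)$ depends only on the class of $s$ in $\Pic(\cO)=K^\times\backslash\widehat K^\times/\widehat\cO^\times$. Define
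\[
P_\chi(\psi):=\sum_{s\in\Pic(\cO)}\chi(s)\psi(\Lambda_s).
\]
The function $|\psi|$ descends to the modular surface, where the $\Lambda_s$ give the $h(\Delta)$ points of $\Gamma\backslash\cZ_\Delta$.

\begin{proposition}\label{prop:periods}
We have
\[
\sum_{\Delta\in\cD}|\Delta|^{-3/2}\sum_{\chi\in\cX(\Delta,k)}|P_\chi(\psi)|^6\ll X^\eps\big(Xk^2+|\cD|X^{3/2}\big)\,\cN_k(\psi)^6.
\]
\end{proposition}
\begin{proof}
The ratio of two elements of $\cX(\Delta,k)$ is a character of $\Pic(\cO)$. By \eqref{eq:HY} and Lemma \ref{lem:linnik}, the left side is therefore
\[
\ll X^{1/2+\eps}\big(X^{1/2}+|\cD|X/k^2\big)\sum_{z\in\Gamma\backslash\cZ}\frac{|\psi(z)|^6}{m(z)}.
\]
It remains to bound the last sum by $O(k^2\cN_k(\psi)^6)$.

The function $u:=|\psi|$ on the upper half-plane is locally Lipschitz, and its gradient is controlled by the first derivatives of $\psi$. Let $B_z$ be the disc of radius $1/k$ about $z$. The Sobolev embedding $W^{1,6}\subset L^\infty$, rescaled to $B_z$, gives
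\[
u(z)^6\ll k^2\int_{B_z}\big(u^6+k^{-6}|\nabla u|^6\big).
\]
If a point lies in exactly $r$ of the discs $B_z$, $z\in\cZ$, then each of their centers satisfies $m(z)\ge r$. Hence $\sum_{z\in\cZ}1_{B_z}/m(z)\le1$. Summing over $\Gamma\backslash\cZ$ and unfolding gives the required bound.
\end{proof}

\section{Proofs of the main applications}\label{sec:main}

By a dyadic decomposition, it suffices in each case to bound the contribution of $\Delta\in\cD$ by
\begin{equation}\label{eq:target}
(Xk)^\eps\big(Xk^2+|\cD|X^{3/2}\big).
\end{equation}

\subsection{The case of Theorem \ref{thm:cubic}}
Let $\varphi_k\in\pi$ be a unit vector of weight $2k$. Waldspurger's formula \cite{W}, in the explicit form \cite[Thm 1.8]{CST}, gives
\[
L(\pi\times\theta_\chi,1/2)\asymp|\Delta|^{-1/2}|P_\chi(\varphi_k)|^2\qquad(\chi\in\cX(\Delta,k)).
\]
The constants depend only on $\pi$. They do not depend on $k$ because the archimedean local integral is that of the matrix coefficient of a unit eigenvector, against the inverse of its eigencharacter, over a compact torus. Proposition \ref{prop:periods} and Lemma \ref{lem:weight} now give \eqref{eq:target}. \qed

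\subsection{The approximate functional equation}
Let $L(s)=\sum b(m)m^{-s}$ be a cuspidal $L$-function of degree two whose analytic conductor at $1/2+it$ is $O(C)$. We use the following standard consequence of \cite[Thm 5.3, Prop 5.4]{IK}, obtained by a smooth dyadic decomposition and Mellin inversion:
\begin{equation}\label{eq:AFE}
L(\tfrac12+it)\ll1+C^\eps\sum_N\int_{|\tau|\le C^\eps}\Big|\sum_m\frac{b(m)}{m^{1/2+it+i\tau}}V\Big(\frac mN\Big)\Big|\,d\tau.
\end{equation}
Here $N$ runs over the terms in $[1/2,C^{1/2+\eps}]$ of any prescribed geometric progression of ratio $2$. The function $V$ is supported in $[1/2,2]$, has bounded derivatives, and depends only on $C$.

\subsection{The case of Theorem \ref{thm:hecke}}
We apply \eqref{eq:AFE} to $L(\bar\chi,s)$ with $t=0$ and $C=Xk^2$. We take $N=M|\Delta|^{1/2}/2$ with $M\in2^\Z$, so that $M\ll kC^\eps$. Put
\[
V_\tau(x):=x^{-1/2-i\tau}V(x),\qquad f_M(v):=V_\tau(|v|^2/M)(v/\bar v)^k.
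\]
These functions do not depend on $\Delta$ or $\chi$. We claim that
\begin{equation}\label{eq:unfold}
|\cO^\times|\sum_{\mathfrak a}\bar\chi(\mathfrak a)V_\tau(\mathrm N\mathfrak a/N)=\sum_{d\ge1}P_\chi(E_{f_{M/d^2}}),
\end{equation}
where $\mathfrak a$ runs over the ideals of $\cO_K$ coprime to $c$.

The right side of \eqref{eq:unfold} is a sum over $s\in\Pic(\cO)$ and all nonzero $\beta\in K\cap s\widehat\cO$. Substituting $s'=\beta/s$ turns it into $|\cO^\times|$ times the sum of $\bar\chi(s')V_\tau(\mathrm Ns'/N)$ over $s'\in(\widehat\cO\cap\widehat K^\times)/\widehat\cO^\times$. For $p\mid c$, the non-units of $\cO_p$ form the set $p\cO'_p$, where $\cO'$ is the order of conductor $c/p$. This set is stable under $(\cO'_p)^\times$, on which $\chi$ is nontrivial. The terms for which $s'$ is not a unit at $p$ therefore cancel. The remaining terms correspond to the ideals $\mathfrak a$, which proves \eqref{eq:unfold}.

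Set $T_M(\chi):=(M|\Delta|^{1/2})^{-1/2}P_\chi(E_{f_M})$. By \eqref{eq:unfold}, the sum over $m$ in \eqref{eq:AFE} is $\ll\sum_{d\ll C}d^{-1}|T_{M/d^2}(\chi)|$. By Minkowski's inequality, it suffices to bound $\sum_{\Delta\in\cD}\sum_\chi|T_M(\chi)|^6$ by \eqref{eq:target} for each real $0<M\ll kC^\eps$ and each $|\tau|\le C^\eps$.

For $M\ge1$, this follows from Proposition \ref{prop:periods} and Lemma \ref{lem:lattice}.

Suppose $M<1$, and put $Z:=M|\Delta|^{1/2}$. A lattice of covolume one has $O(1)$ primitive vectors with $|v|^2\le2$, so $E_{f_M}\ll1$. Moreover, $E_{f_M}(\Lambda_s)$ vanishes unless the corresponding class contains a form with leading coefficient $a\le Z$. The number of such classes is at most
\[
\sum_{a\le Z}\#\{b\bmod 2a:b^2\equiv\Delta\bmod 4a\}\ll X^\eps\sum_{a\le Z}\gcd(a,\Delta)\ll X^\eps Z.
\]
The Hausdorff--Young inequality now gives
\[
\sum_{\chi\in\cX(\Delta,k)}|T_M(\chi)|^6\ll Z^{-3}h(\Delta)(X^\eps Z)^5\ll X^{3/2+\eps}.
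\]
Summing over $\Delta\in\cD$ completes the proof. \qed

\section{Twists by Dirichlet characters}\label{sec:twist}

In this section $t$ is large and $V$ is as in \eqref{eq:AFE}. Put
\[
S(\alpha):=\sum_m\frac{\lambda(m)}{m^{1/2+it}}V\Big(\frac mN\Big)e(m\alpha),
\]
and define $S(\chi)$ in the same way, with $\chi(m)$ in place of $e(m\alpha)$.

\subsection{Restriction to a closed horocycle}

\begin{lemma}\label{lem:horo}
For $1\le N\le t^2$, we have $\int_0^1|S(\alpha)|^6\,d\alpha\ll t^{2+\eps}/N$.
\end{lemma}
\begin{proof}
Let $\varphi\in\pi$ have Kirillov function $V(y)y^{-it}$. By \eqref{eq:fourier}, we have $|S(\alpha)|=|\varphi(n(\alpha)a(1/N))|$. By \S\ref{sec:cusp}, each of the vectors
\begin{equation}\label{eq:three}
\varphi,\qquad(\mathbf h+it)\varphi,\qquad t^{-2}\mathbf f\varphi
\end{equation}
has a Kirillov function of the same form. Lemma \ref{lem:dyadic} bounds their $L^6$-norms by $O(t^\eps)$.

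Consider the elements
\[
g=n(\alpha)a(y/N)n'(z),\qquad 0\le\alpha<1,\quad1\le y\le2,\quad0\le z\le(2t^2)^{-1}.
\]
They have distinct images in $[G]$. Indeed, suppose $g_1g_2^{-1}\in\PGL_2(\Z)$. Normalized to have determinant one, this matrix has lower left entry $\pm(z_1-z_2)N/\sqrt{y_1y_2}$. That entry is an integer of modulus less than $1$, so $z_1=z_2$. The matrix is then unipotent, which forces $y_1=y_2$ and $\alpha_1=\alpha_2$. On this set, Haar measure is $\asymp N\,d\alpha\,dy\,dz$.

For fixed $\alpha$, put $U(y,z):=y^{it}\varphi(g)$. Then
\[
\partial_zU=y^{it}(\mathbf f\varphi)(g),\qquad y\partial_yU=y^{it}\big((\mathbf h+it-z\mathbf f)\varphi\big)(g).
\]
The Sobolev embedding in the variables $(y,t^2z)$ gives
\[
|S(\alpha)|^6=|U(1,0)|^6\ll t^2\sum_\psi\iint|\psi(g)|^6\,dy\,dz,
\]
where $\psi$ runs over \eqref{eq:three}. Integrating over $\alpha$ proves the lemma.
\end{proof}

\subsection{Small sets of characters}

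\begin{lemma}\label{lem:few}
Let $1\le N\le t^2$. Let $\mathcal R$ be a set of primitive characters whose conductors are at most $Q$ and take at most $R$ distinct values. Then
\[
\sum_{\chi\in\mathcal R}|S(\chi)|^6\ll Q^2t^{2+\eps}(1+RQ/N).
\]
\end{lemma}
\begin{proof}
Let $\mathcal F\subset\R$ be the set of reduced fractions whose denominator is one of these conductors. For $\alpha\in\mathcal F$, let $m(\alpha)$ be the number of points of $\mathcal F$ within distance $2/N$ of $\alpha$. Lemma \ref{lem:horo} applies to $N^{-1}S'$ as well as to $S$. Arguing as in Proposition \ref{prop:periods}, with intervals in place of discs, we get
\[
\sum_{\alpha\in\mathcal F/\Z}\frac{|S(\alpha)|^6}{m(\alpha)}\ll N\int_0^1\big(|S|^6+N^{-6}|S'|^6\big)\ll t^{2+\eps}.
\]

For given $q$ and $q'$, the integer $aq'-a'q$ is a multiple of $\gcd(q,q')$, and each value arises from at most $\gcd(q,q')$ residues $a\bmod q$. Hence there are $O(qq'/N)$ pairs $(a,a')$ with $0\le a<q$ and $0<|a/q-a'/q'|\le2/N$. It follows that
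\[
\sum_{a\in(\Z/q\Z)^\times}m(a/q)\ll q(1+RQ/N).
\]
For primitive $\chi$ modulo $q$, we have $|S(\chi)|=q^{-1/2}|\sum_a\bar\chi(a)S(a/q)|$. We apply \eqref{eq:HY} to $(\Z/q\Z)^\times$ and sum over $q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:twist}}
We apply \eqref{eq:AFE} with $C=(Qt)^2$ and absorb $\tau$ into $t$. It then suffices to prove
\begin{equation}\label{eq:goal}
\sum_\chi|S(\chi)|^6\ll Q^2t^{2+\eps}\qquad(N\le(Qt)^{1+\eps}),
\end{equation}
where $\chi$ runs over the primitive characters of conductor at most $Q$. Note that $N\le t^2$.

By the Rankin--Selberg bound $\sum_{m\le x}|\lambda(m)|^2\ll x$, we have $|S(\chi)|^2\ll N$. The multiplicative large sieve \cite[Thm 7.13]{IK}, applied to $S(\chi)$ and to $S(\chi)^2$, gives
\begin{equation}\label{eq:LS}
\sum_\chi|S(\chi)|^2\ll Q^2+N,\qquad\sum_\chi|S(\chi)|^4\ll t^\eps(Q^2+N^2).
\end{equation}
If $N\le Q$, the left side of \eqref{eq:goal} is thus $O(Q^3t^\eps)$, which is acceptable. If $N\ge Q^2$, then \eqref{eq:goal} follows from Lemma \ref{lem:few} with $R=Q$.

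Suppose finally that $Q<N<Q^2$. Let $\mathcal R$ consist of the $\lceil N/Q\rceil$ characters with the largest values of $|S(\chi)|$, or of all the characters if there are fewer. By Lemma \ref{lem:few}, they contribute $O(Q^2t^{2+\eps})$. Every other character therefore satisfies
\[
|S(\chi)|^6\ll Q^3t^{2+\eps}/N.
\]
Combining this with each of the bounds \eqref{eq:LS}, we see that the other characters contribute
\[
\ll t^\eps\min\big(Q^4t^{4/3}N^{-2/3},\ Qt^{2/3}N^{5/3}\big)\le t^\eps Q^{22/7}t^{8/7}.
\]
In the last step we bounded the minimum by the geometric mean with weights $5/7$ and $2/7$. For $Q\le t^{3/4}$, we have $Q^{22/7}t^{8/7}\le Q^2t^2$. This proves \eqref{eq:goal}. \qed

\end{document}
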